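# Asymptotically inner automorphisms and the homotopy groups of automorphism groups of stably finite classifiable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kishimoto and Kumjian computed the approximately inner automorphisms modulo the asymptotically inner ones for simple unital AT algebras of real rank zero. We extend their theorem to all finite, unital, simple, separable, nuclear, $\mathcal Z$-stable C\*-algebras satisfying the UCT. For these algebras we also determine which automorphisms are homotopic to inner ones, and we compute all homotopy groups of the automorphism group. These results follow from a classification of full embeddings, up to asymptotic unitary equivalence and up to homotopy, in which neither algebra need be simple.

## 1. Introduction

### The invariant

For a unital C\*-algebra $D$ with tracial states, put $V(D)=\operatorname{Aff}T(D)$. A self-adjoint $h\in M_n(D)$ defines $\hat h\in V(D)$ through the unnormalized traces, and $\rho:K_0(D)\to V(D)$ is the usual pairing. The de la Harpe–Skandalis determinant of a piecewise smooth unitary path $f$ is
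$$\operatorname{Det}(f)(\tau)=\frac1{2\pi i}\int\tau(\dot f f^*)\,dt .$$
It is invariant under homotopies fixing the endpoints, and so extends to continuous paths.

Two \*-homomorphisms $\varphi,\psi:A\to D$ are *asymptotically equivalent* if $\varphi=\lim_{t\to\infty}\operatorname{Ad}u_t\circ\psi$ pointwise, for a continuous path of unitaries $(u_t)_{t\ge0}$ in $D$. The equivalence is *strong* if one can take $u_0=1$. Spaces of homomorphisms carry the point-norm topology.

Suppose that $\varphi$ and $\psi$ agree on K-theory and on traces. The mapping torus
$$M=\{(a,f)\in A\oplus C([0,1],D): f(0)=\varphi(a),\ f(1)=\psi(a)\}$$
gives extensions $0\to K_{i+1}(D)\to K_i(M)\to K_i(A)\to0$. The *rotation map* $R:K_1(M)\to V(D)$, $R[(v,f)]=\operatorname{Det}(f)$, extends $\rho$.

Following [KK2], $\operatorname{OrderExt}(K_1(A),K_0(D))$ is the group, under Baer sum, of isomorphism classes of pairs $(E,R)$. Here $E$ is an extension of $K_1(A)$ by $K_0(D)$ and $R:E\to V(D)$ is a homomorphism extending $\rho$. Put
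$$\mathcal E(A,D)=\operatorname{OrderExt}(K_1(A),K_0(D))\oplus\operatorname{Ext}(K_0(A),K_1(D)),$$
$$\tilde\eta(\psi,\varphi)=\big([(K_1(M),R)],[K_0(M)]\big)\in\mathcal E(A,D).$$
For automorphisms write $\tilde\eta(\alpha)=\tilde\eta(\alpha,\mathrm{id})$.

As in [KK2], $\overline{\operatorname{Inn}}(A)$ and $\operatorname{AInn}(A)$ are the groups of approximately and asymptotically inner automorphisms. The group $\operatorname{HInn}(A)$ consists of the automorphisms homotopic within $\overline{\operatorname{Inn}}(A)$ to an inner one.

### Previous results

Kishimoto and Kumjian [KK2] proved that $\overline{\operatorname{Inn}}(A)/\operatorname{AInn}(A)\cong\mathcal E(A,A)$ for simple unital AT algebras of real rank zero. For $\overline{\operatorname{Inn}}(A)/\operatorname{HInn}(A)$ they obtained a surjection onto the sum of the two Ext groups [KK1].

The asymptotic classification was extended to tracial rank zero by Lin [L1] and Lin–Niu [LN1], and to tracial rank at most one in [L2, LN2]. The most general version I know is that of Gong, Lin and Niu [GLN, §§27–28]. It treats simple algebras $C\otimes U$, where $C$ has generalized tracial rank at most one and $U$ is a UHF algebra of infinite type.

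For general simple nuclear $\mathcal Z$-stable codomains, Carrión, Gabe, Schafhauser, Tikuisis and White [CGSTW] classify embeddings up to *approximate* unitary equivalence. Gabe and Miller [GM] give a stable version, and introduce an invariant $K_1^\Delta$ of asymptotic equivalence.

Homotopy groups of automorphism groups were computed for UHF and AF algebras by Thomsen and Nistor [T1, N], for Kirchberg algebras by Dadarlat [D], and for strongly self-absorbing algebras by Dadarlat and Pennig [DP].

### New results

In Theorems A and B, $A$ is unital, simple, separable, nuclear and $\mathcal Z$-stable, satisfies the UCT, and has a tracial state. Let $\operatorname{Aut}_{\rm Ell}(A)$ be the group of automorphisms acting trivially on $K_*(A)$ and on $T(A)$. Let $\Lambda$ be the closure of $\rho(K_0(A))$ in $V(A)$. For a homomorphism $h:K_1(A)\to V(D)$, write $[h]\in\mathcal E(A,D)$ for the class of the split extensions with $R(x,y)=\rho(x)+h(y)$.

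**Theorem A.**

1. $\tilde\eta$ induces an isomorphism $\operatorname{Aut}_{\rm Ell}(A)/\operatorname{AInn}(A)\cong\mathcal E(A,A)$.
2. It restricts to an isomorphism
$$\overline{\operatorname{Inn}}(A)/\operatorname{AInn}(A)\cong\{[(E,R)]:E\text{ is pure},\ R(E)\subset\Lambda\}\oplus\operatorname{PExt}(K_0(A),K_1(A)).$$
3. An automorphism $\alpha\in\overline{\operatorname{Inn}}(A)$ lies in $\operatorname{HInn}(A)$ if and only if $\tilde\eta(\alpha)=[h]$ for some $h$ in the path component of $0$ in $\operatorname{Hom}(K_1(A),\Lambda)$, with the topology of pointwise convergence. In particular, if $\Lambda=V(A)$, then
$$\overline{\operatorname{Inn}}(A)/\operatorname{HInn}(A)\cong\operatorname{PExt}(K_1(A),K_0(A))\oplus\operatorname{PExt}(K_0(A),K_1(A)).$$

For the infinite-dimensional algebras of [KK2], $\Lambda=V(A)$ and all extensions are pure. So (2) contains the theorem of [KK2], and (3) shows that the surjection of [KK1] is an isomorphism.

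Let $C_A=\{f\in C([0,1],A):f(0)\in\mathbb C1,\ f(1)=0\}$. Let $\Gamma(A)$ be the group of unital order automorphisms of $V(A)$ fixing $\rho(K_0(A))$ pointwise, with the topology of pointwise convergence.

**Theorem B.** For every $k\ge1$,
$$\pi_k(\operatorname{Aut}(A))\cong KK(C_A,S^{k+1}A)\oplus\pi_k(\Gamma(A)).$$
An automorphism $\alpha$ is homotopic in $\operatorname{Aut}(A)$ to an inner one if and only if $[\alpha]=1$ in $KK(A,A)$ and $V(\alpha)$ lies in the identity path component of $\Gamma(A)$. An inner automorphism $\operatorname{Ad}u$ is homotopic to the identity if and only if $[u]=f([1])$ for some $f\in\operatorname{Hom}(K_0(A),K_1(A))$.

Both theorems come from results on embeddings. Call $D\neq0$ *admissible* if it is unital, separable, nuclear and $\mathcal Z$-stable, and every nonzero quotient of $D$ has a tracial state. Then $M_n(D)$ and $C(X,D)$, for $X$ compact metrizable, are admissible, and $V(C(X,D))=C(X,V(D))$. A positive $b\in D$ is full exactly when $\hat b$ is strictly positive.

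A *trace map* is a positive unital linear map $\gamma:V(A)\to V(D)$. It is *faithful* if $\gamma(\hat a)$ is strictly positive for every nonzero $a\in A_+$. It is *compatible* with $\kappa\in KK(A,D)$ if $\rho\kappa_0=\gamma\rho$ on $K_0(A)$, where $\kappa_i$ denotes the map induced on $K_i$. A homomorphism is *full* if it sends nonzero elements to full elements. For unital $\varphi$ into an admissible algebra, this says that $V(\varphi)$ is faithful.

In Theorems C and D, $A$ is unital, separable and nuclear, satisfies the UCT and has a tracial state, and $D$ is admissible. Let $\operatorname{Emb}(A,D)$ be the space of unital full \*-homomorphisms, and $\operatorname{Emb}_\gamma(A,D)$ the subspace with trace map $\gamma$.

**Theorem C.**

1. Every compatible pair $(\kappa,\gamma)$, with $\kappa_0[1]=[1]$ and $\gamma$ faithful, is induced by an element of $\operatorname{Emb}(A,D)$.
2. Fix $\varphi\in\operatorname{Emb}(A,D)$, and consider the unital $\psi$ agreeing with $\varphi$ on K-theory and traces. The map $\psi\mapsto\tilde\eta(\psi,\varphi)$ induces a bijection from their asymptotic equivalence classes onto $\mathcal E(A,D)$.

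**Theorem D.** Let $\mathcal X$ be $\operatorname{Emb}(A,D)$ or $\operatorname{Emb}_\gamma(A,D)$, and let $\varphi,\psi\in\mathcal X$.

1. $\varphi$ is homotopic in $\mathcal X$ to a unitary conjugate of $\psi$ if and only if $[\varphi]=[\psi]$ in $KK(A,D)$.
2. $\operatorname{Ad}u\circ\varphi$ is homotopic to $\varphi$ in $\mathcal X$ if and only if $[u]=f([1])$ for some $f\in\operatorname{Hom}(K_0(A),K_1(D))$.
3. $\pi_k(\mathcal X,\varphi)\cong KK(C_A,S^{k+1}D)$ for $k\ge1$.

To my knowledge, Theorems A(1), A(2) and C(2) were known only under tracial approximation or UHF-stability hypotheses, and for simple codomains. I know of no earlier general version of Theorems A(3), B and D for stably finite algebras. The UCT remains a hypothesis throughout.

**Examples.**

- For an irrational rotation algebra, $\Gamma(A)$ is trivial, $K_0(C_A)=\mathbb Z^2$ and $K_1(C_A)=\mathbb Z$. Hence $\pi_k(\operatorname{Aut}(A))\cong\mathbb Z^6$ for all $k\ge1$.
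- If $K_0(A)=\mathbb Z$, then $\rho:K_0(A)\to\Lambda$ is an isomorphism, so any $R$ with values in $\Lambda$ trivializes its extension. Thus $\overline{\operatorname{Inn}}(A)=\operatorname{AInn}(A)$, whatever $K_1(A)$ is. For $K_1(A)=\mathbb Q$, no nonzero class in $\operatorname{PExt}(\mathbb Q,\mathbb Z)\ne0$ comes from an approximately inner automorphism, in contrast with [KK1].

**Method.** We apply the trace-kernel method of Schafhauser [S] and [CGSTW] to continuous paths in place of sequences. The main new step is in §4. There the determinant of a path identifies the obstruction to uniqueness with $\tilde\eta$, and shows when an asymptotic morphism can be conjugated to a homomorphism. Allowing the codomain $C(X,D)$ then gives the homotopy results.

The recent preprint [X], on cocycle conjugacy of group actions, also compares KK-classes with traces in an auxiliary algebra whose K-theory is given by traces. I have seen only excerpts of it and use nothing from it.

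## 2. Background

### Conventions for KK

Write $A^\dagger$ for the forced unitization. For nonseparable $B$, define $KK(A,B)$ as the direct limit over separable subalgebras of $B$, as in [CGSTW]. For separable nuclear $A$, every extension gives a long exact sequence in the second variable. The UCT passes to this limit because $K_*(A)$ is countable.

Let $a,b:B\to B'$ be \*-homomorphisms whose difference takes values in an ideal $I$. This *Cuntz pair* induces a natural map $[a,b]_*:KK(A,B)\to KK(A,I)$, and for separable $B$ it has a class $[a,b]\in KK(B,I)$. On $K_1$ it acts by $[v]\mapsto[a(v)b(v)^*]$. The image of $[a,b]$ in $KK(B,B')$ is $[a]-[b]$. Conjugating $a$ by a unitary in $1+I$ does not change $[a,b]$.

### Formal properties of $\tilde\eta$

The algebraic argument of [KK2, Proposition 4.3] gives an exact sequence
$$0\to\frac{\operatorname{Hom}(K_1(A),V(D))}{\rho\circ\operatorname{Hom}(K_1(A),K_0(D))}\xrightarrow{h\mapsto[h]}\mathcal E(A,D)\to\bigoplus_{i=0,1}\operatorname{Ext}(K_i(A),K_{i+1}(D))\to0.\tag{1}$$

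Up to signs, the UCT identifies the image of $\tilde\eta(\psi,\varphi)$ on the right with $[\psi]-[\varphi]$. So $[\psi]=[\varphi]$ exactly when $\tilde\eta(\psi,\varphi)=[h]$ for some $h$. One may then take $h=R\circ s$ for any splitting $s:K_1(A)\to K_1(M)$. In this case, for unital $\sigma:D\to D_1$, the induced map of mapping tori gives
$$\tilde\eta(\sigma\psi,\sigma\varphi)=[V(\sigma)\circ h].\tag{2}$$

Concatenation of paths realizes the Baer sum and adds determinants, as in [KK2, Lemma 2.3]. Therefore
$$\tilde\eta(\psi_2,\psi_0)=\tilde\eta(\psi_2,\psi_1)+\tilde\eta(\psi_1,\psi_0).\tag{3}$$

### Quoted results

Let $D$ be admissible. Put $\|x\|_2=\sup_{\tau\in T(D)}\tau(x^*x)^{1/2}$ and $D^\infty=\ell^\infty(D)/\{(x_n):\|x_n\|_2\to0\}$.

**(Q1) Classification by traces** [CETW, Theorem A and §2]. Let $B$ be unital, separable and nuclear.

- Every continuous affine map $T(D^\infty)\to T(B)$ is induced by a unital \*-homomorphism $B\to D^\infty$, unique up to unitary equivalence.
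- The limit traces $(x_n)\mapsto\lim_\omega\tau_n(x_n)$ have dense convex hull in $T(D^\infty)$.
- For separable self-adjoint $S\subset D^\infty$, each unitary of $D^\infty\cap S'$ is $e^{ih}$ for a self-adjoint $h\in D^\infty\cap S'$.

**(Q2) $\mathcal Z$-stability.**

- A separable unital algebra with a central sequence of unital copies of $\mathcal Z$ is $\mathcal Z$-stable. This property passes to ideals and quotients [TW].
- The two factor embeddings $\mathcal Z\to\mathcal Z\otimes\mathcal Z$ are homotopic [DW, Theorem 2.2].
- In a unital $\mathcal Z$-stable algebra, a unitary with trivial $K_1$-class is homotopic to $1$, and full projections with the same $K_0$-class are equivalent [J].
- The Cuntz semigroup of a $\mathcal Z$-stable algebra is almost unperforated [R1, Theorem 4.5].

We also use the standard comparison consequence. If $a,b$ are positive matrices over an admissible $D$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(D)$, then $a\precsim b$. Indeed, $b$ is full, so [R1, Proposition 3.2] applies to $(a-\varepsilon)_+$ and $b$, and quasitraces on $D$ are traces by Haagerup's theorem.

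**(Q3) Stability** [HR]. A separable C\*-algebra $I$ is stable if every positive contraction in $I$ is a norm limit of elements $x^*x$ with $x\in I$ and $x^2=0$.

**(Q4) Absorption.** Let $A$ be separable and nuclear, and let $I$ be separable, stable and $\mathcal Z$-stable. A \*-homomorphism from $A$ to $\mathcal M(I)$ or $\mathcal M(I)/I$ is absorbing if its unital extension to $A^\dagger$ is full. This is the Elliott–Kucerovsky theorem in the form given in [CGSTW, §5]. We use three consequences of absorption.

- An absorbing extension with trivial class in $\operatorname{Ext}(A,I)$ splits.
- If $\sigma:A\to\mathcal M(I)$ is absorbing, every element of $KK(A,I)$ is the class of a Cuntz pair $(\sigma',\sigma)$ [CGSTW, §5].
- If $(\sigma',\sigma)$ is a Cuntz pair of absorbing maps with class zero, then $\sigma=\lim_s\operatorname{Ad}v_s\circ\sigma'$ for a continuous path of unitaries $v_s\in1+I$ with $v_0=1$ [Sz, Theorem A]. The $\mathcal Z$-stable case needed here is due to Farah and Szabó; see [Sz].

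## 3. The trace-kernel extension for paths

In §§3–5, $D$ is admissible, $V=V(D)$, and $A$ is separable, nuclear and satisfies the UCT. We do not assume that $A$ is unital. Let $P=C_b([0,\infty),D)$, and let $\iota:D\to P$ be the inclusion of constants, which we often suppress. Define C\*-subalgebras $P_0\subset P_2\subset F\subset P$ by
$$P_0=C_0([0,\infty),D),\qquad P_2=\{f:\|f(t)\|_2\to0\},$$
$$F=\{f:\|f(t)-f(s)\|_2\to0\text{ as }s,t\to\infty\}.$$
Put
$$D_c=P/P_0,\qquad J=P_2/P_0,\qquad Q=P/P_2=D_c/J,$$
and write $q$ for the quotient maps onto $Q$. Since $P_0$ is contractible, we identify $KK(\cdot,B)$ with $KK(\cdot,B/P_0)$ for $B=P_2,F,P$. Finally, put
$$W=C([0,\infty),V)/C_0([0,\infty),V).$$
Let $V_b\subset W$ be the image of the bounded functions, and regard $V\subset V_b$ as the constants.

**Lemma 3.1.** $K_1(Q)=0$, and $[q(h)]\mapsto\hat h$ is an isomorphism $K_0(Q)\cong V_b$. Here $h$ is a self-adjoint lift of a projection over $Q$.

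*Proof.* By (Q1) for the algebras $M_n(D)$, we have $K_1(D^\infty)=0$. We claim that the trace gives an isomorphism $K_0(D^\infty)\cong\ell^\infty(V)/c_0(V)$.

Projections with the same image agree on limit traces, hence on all traces. They are therefore equivalent, by (Q1) with $B=\mathbb C^2$. For surjectivity, let $g_n\in V$ with $0\le g_n\le1$, and write $g_n=\hat h_n$ with $(h_n)$ bounded and self-adjoint. The resulting $h\in D^\infty$ has $0\le\tau(h)\le1$ for all traces $\tau$. So (Q1) gives a projection with the same traces as $h$. Such sequences $(g_n)$ generate $\ell^\infty(V)$, which proves the claim.

Let $D'=C([0,1],D)$, and let $\sigma$ be the shift of $D^\infty$. The map $f\mapsto\big((f(n+\cdot))_n,(f(n))_n\big)$ gives
$$Q\cong\{(x,y)\in(D')^\infty\oplus D^\infty: x(0)=y,\ x(1)=\sigma(y)\}.\tag{4}$$
Injectivity is clear. For surjectivity, add the $\|\cdot\|_2$-null correction $s\,(x_{n+1}(0)-x_n(1))$ to $x_n(s)$, and concatenate.

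The endpoint map $(D')^\infty\to D^\infty\oplus D^\infty$ is surjective, and by linear interpolation it is surjective on $K_0$. The Mayer–Vietoris sequence of (4) now shows that $K_1(Q)=0$ and that $K_0(Q)$ is the pullback of the $K_0$-groups. The argument used for (4) identifies that pullback with $V_b$. ∎

Since $V_b$ is divisible, the UCT gives
$$KK(A,Q)=\operatorname{Hom}(K_0(A),V_b),\qquad KK(A,SQ)=\operatorname{Hom}(K_1(A),V_b).\tag{5}$$

**Lemma 3.2.**

(a) If $b\in P_+$ and $\liminf_t\min_\tau\tau(b(t))>0$, then the image of $b$ is full in $D_c$.

(b) Every separable subset of $D_c$ lies in a separable unital $\mathcal Z$-stable subalgebra $E$ such that $E\cap J$ is stable.

*Proof.* Put $D_k=C([k,k+2],D)$. Choose continuous real functions $f_k$ vanishing outside $(k,k+2)$, with $\sum f_k^2=1$ on $[1,\infty)$. Given uniformly bounded matrices $y_k$ of a fixed size over $D_k$, for all large $k$, we can *glue* them into two matrices over $P$:
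$$y_{\rm ev}=\sum_{k\text{ even}}f_ky_k,\qquad y_{\rm odd}=\sum_{k\text{ odd}}f_ky_k.$$
Within each sum, the products of distinct functions $f_k$ vanish.

(a) Assume $\|b\|\le1$ and $\hat b(t)\ge2c>0$ for large $t$. Fix $m>1/c$. For large $k$, comparison in $D_k$ gives $1\precsim(b-c)_+\otimes1_m$. So there is a column $y_k$ with $y_k^*(b\otimes1_m)y_k=1$ and $\|y_k\|\le c^{-1/2}$. Gluing gives
$$y_{\rm ev}^*(b\otimes1_m)y_{\rm ev}+y_{\rm odd}^*(b\otimes1_m)y_{\rm odd}=1\quad\text{in }D_c.$$

(b) Write $D\cong D\otimes\mathcal Z^{\otimes\infty}$, and join consecutive factor embeddings of $\mathcal Z$ using (Q2). This gives a continuous, asymptotically central path of unital embeddings $\sigma_s:\mathcal Z\to D$.

Given a separable subset of $D_c$, choose a countable family in $P$ representing a dense subset of it. Each member has compact range on bounded intervals. So, if the continuous function $s(t)$ grows fast enough, $(\sigma_{s(t)})_t$ defines a unital copy of $\mathcal Z$ in $D_c$ commuting with the subset. Iterating and using (Q2), we see that every separable subset lies in a separable $\mathcal Z$-stable subalgebra. In particular, Cuntz comparison over $D_c$ is almost unperforated.

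Let $a\in J$ be a positive contraction and let $\varepsilon>0$. Lift $a$ to a positive contraction in $P_2$. For any $n$, comparison gives $(a-\varepsilon/2)_+\otimes1_n\precsim1$ in $D_k$ for large $k$. Hence $(a-\varepsilon)_+\otimes1_n=y_k^*y_k$ for contractive rows $y_k$. Gluing gives
$$(a-\varepsilon)_+\otimes1_n\precsim1\oplus1\quad\text{over }D_c,\text{ for every }n.$$

By (a), $b=(1-a/\varepsilon)_+$ is full, so $1\precsim b\otimes1_m$ for some $m$. Taking $n=2m+1$ and using almost unperforation, we get $(a-\varepsilon)_+\precsim b$. Thus there is $x$ with $x^*x=(a-2\varepsilon)_+$ and $xx^*\in\overline{bD_cb}$. Then $x\in J$ and $x^2=0$.

Now choose separable unital subalgebras $E_1\subset E_2\subset\cdots$ containing the given subset. Let $E_{n+1}$ contain a unital copy of $\mathcal Z$ commuting with $E_n$. Let it also contain the elements $x$ just constructed, for rational $\varepsilon$ and for $a$ in a countable dense set of positive contractions of $E_n\cap J$. By (Q2) and (Q3), $E=\overline{\bigcup E_n}$ has the required properties. ∎

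**Lemma 3.3.**

(a) Every unitary of $Q$ lifts to a unitary of $P$ equal to $1$ on $[0,1]$.

(b) If $\varphi,\psi:A\to D$ agree on traces, there is a unitary $u\in P$ with $q\circ\operatorname{Ad}u\circ\psi=q\circ\varphi$.

(c) For every trace map $\gamma:V(A^\dagger)\to V$ there is a \*-homomorphism $\theta:A\to F/P_2\subset Q$ such that $\hat f(t)\to\gamma(\hat a)$ whenever $a=a^*\in A^\dagger$ and $f=f^*$ lifts $\theta^\dagger(a)$.

*Proof.* (a) By Lemmas 3.1 and 3.2, the unitary has trivial $K_1$-class in some separable $\mathcal Z$-stable subalgebra $q(E)$. By (Q2) it is a product of exponentials. Lift the exponents to self-adjoint functions vanishing on $[0,1]$.

(b) By (Q1), there is a unitary $w=(w_n)\in D^\infty$ with $\operatorname{Ad}w\circ\psi=\varphi$. The unitary $\sigma(w)w^*$ commutes with $\varphi(A)$, so it equals $e^{ih}$ for a self-adjoint $h=(h_n)$ commuting with $\varphi(A)$. For $0\le s\le1$,
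$$\|[e^{ish_n},\varphi(a)]\|_2\le\|[h_n,\varphi(a)]\|_2 .$$
Hence $(s\mapsto e^{ish_n}w_n)_n$ is a unitary of $(D')^\infty$ conjugating $\psi$ to $\varphi$. Its endpoints are $w$ and $\sigma(w)$, so by (4) it defines a unitary of $Q$. Apply (a).

(c) By (Q1) and the Choi–Effros theorem, there are completely positive contractions $\theta_n:A\to D$ that are asymptotically multiplicative in $\|\cdot\|_2$ and satisfy $\widehat{\theta_n(a)}\to\gamma(\hat a)$ for self-adjoint $a$.

Fix a finite set $\mathcal F\subset A$ and $\varepsilon>0$. For all large $m$ and all $n\ge m$, there is a unitary $v\in D$ with $\|v\theta_n(a)v^*-\theta_m(a)\|_2<\varepsilon$ on $\mathcal F$. Otherwise two subsequences would define homomorphisms into $D^\infty$ with the same traces that are not conjugate by an exponential, contrary to (Q1).

We may therefore pass to a subsequence and conjugate successively so that $(\theta_n(a))_n$ is $\|\cdot\|_2$-Cauchy for each $a$. Linear interpolation gives $\theta$. ∎

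A *lift* of $\theta:A\to Q$ means a \*-homomorphism $\Phi:A\to D_c$ with $q\Phi=\theta$. We write $(\Phi_t)$ for a completely positive contractive map $A\to P$ representing $\Phi$.

**Lemma 3.4.** Let $\theta:A\to Q$ be a \*-homomorphism with $\theta^\dagger$ full.

(a) If $[\theta]\in q_*KK(A,D_c)$, then $\theta$ has a lift.

(b) For each lift $\Phi$ and each $\lambda\in KK(A,J)$, there is a lift $\Psi$ with $[\Psi,\Phi]=\lambda$.

(c) If two lifts satisfy $[\Psi,\Phi]=0$, there is a unitary $u\in P$ with $u(0)=1$ and $\operatorname{Ad}u\circ\Psi=\Phi$ in $D_c$.

*Proof.* Take $E$ as in Lemma 3.2(b), and put $I=E\cap J$. Choose $E$ so large that the given maps, KK-classes and KK-identities are already defined and valid over $0\to I\to E\to q(E)\to0$.

We can also arrange that $\theta^\dagger$ is full in $q(E)$. Indeed, if $(a_k)$ is dense among the positive elements of norm one in $A^\dagger$, every nonzero ideal contains some $(a_k-\frac12)_+$. So only countably many witnesses to fullness are needed.

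The algebra $E$ is the pullback of $\mathcal M(I)$ and $q(E)$ over $\mathcal M(I)/I$. Lifts of $\theta$ to $E$ therefore correspond to lifts to $\mathcal M(I)$ of the induced map $\bar\theta:A\to\mathcal M(I)/I$, whose unitization is full.

Each such lift also has full unitization. To see this, suppose that $K$ is an ideal of $\mathcal M(I)$ and $1=k+x$ with $k\in K$, $x\in I$. By stability there is an isometry $v\in\mathcal M(I)$ with $\|v^*xv\|<1$. Then $v^*kv$ is invertible, so $K=\mathcal M(I)$. By (Q4), $\bar\theta$ and all its lifts are absorbing.

In (a), the Ext class of $\bar\theta$ is the image of $[\theta]$ under the boundary map, which is zero. Thus (a) and (b) follow from (Q4).

In (c), (Q4) gives a path of unitaries $v_s\in1+I$, with $v_0=1$ and $\operatorname{Ad}v_s\circ\Psi\to\Phi$. Lift it to a path of unitaries $\tilde v_s\in P$ with $\tilde v_0=1$. Let $\mathcal F_n\subset A$ be increasing finite sets with dense union. By compactness of $[0,n]$, there are $0<T_n\uparrow\infty$ such that
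$$\|\operatorname{Ad}\tilde v_s(t)(\Psi_t(a))-\Phi_t(a)\|\le\|\operatorname{Ad}v_s(\Psi(a))-\Phi(a)\|+1/n$$
for $t\ge T_n$, $s\le n$ and $a\in\mathcal F_n$. Choose a continuous $s(t)\to\infty$ with $s(0)=0$ and $s(t)\le n$ on $[T_n,T_{n+1}]$. Then $u(t)=\tilde v_{s(t)}(t)$ works. ∎

A *reparametrization* is a continuous map $r:[0,\infty)\to[0,\infty)$ with $r(0)=0$ and $r(t)\to\infty$. It acts on all our path algebras by $r^*f=f\circ r$. The next lemma is a form of the reparametrization argument of Phillips [P].

**Lemma 3.5.** Let $\Psi:A\to D_c$ be a \*-homomorphism. Suppose that for every reparametrization $r$, the maps $r^*\Psi$ and $\Psi$ are conjugate by a unitary of $P$. Then $\Psi=\operatorname{Ad}u\circ\psi$ in $D_c$, for a unitary $u\in P$ and a \*-homomorphism $\psi:A\to D$.

*Proof.* Fix a finite set $\mathcal F\subset A$ and $\varepsilon>0$. We claim that for all large $T$ and all $T'>T$, there is a unitary path $(v_t)_{t\in[T,T']}$ with $v_T=1$ and
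$$\|v_t\Psi_t(a)v_t^*-\Psi_T(a)\|<\varepsilon\qquad(a\in\mathcal F,\ t\in[T,T']).$$

Otherwise there are disjoint intervals $[s_n,t_n]$, tending to infinity, on which no such path exists. Choose a reparametrization $r$ equal to $s_n$ on $[s_n,t_n]$. Let $w\in P$ be a unitary conjugating $\Psi$ to $r^*\Psi$. For large $n$, the path $v_t=w(s_n)^*w(t)$ works on $[s_n,t_n]$, a contradiction.

Apply the claim to increasing finite sets $\mathcal F_n$ with dense union and to $\varepsilon=2^{-n}$. We obtain $T_n\uparrow\infty$ and paths $v^{(n)}$ on $[T_n,T_{n+1}]$. Put $z_t=1$ for $t\le T_1$, and $z_t=z_{T_n}v_t^{(n)}$ on $[T_n,T_{n+1}]$. Then $z_t\Psi_t(a)z_t^*$ is Cauchy for each $a$, and its limit defines a \*-homomorphism $\psi$. Take $u=z^*$. ∎

## 4. Determinants

Let $L=\{f\in P:f(0)=0\}$ and $N=L\cap P_2$. There are extensions
$$0\to N\to L\to Q\to0,\qquad 0\to P_2\to P\to Q\to0,\qquad 0\to N\to P_2\xrightarrow{\mathrm{ev}_0}D\to0.$$
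Denote their boundary maps by $\partial_N$, $\partial$ and $\partial'$, respectively. By (5), $\partial_N$ and $\partial$ are defined on $\operatorname{Hom}(K_1(A),V_b)$. Moreover, $\partial h$ is the image of $\partial_Nh$ in $KK(A,P_2)$. We fix signs so that on K-theory the boundary of a projection with self-adjoint lift $x$ is $[e^{2\pi ix}]$.

For a unitary $v\in M_n(P)$, let $d(v)\in W$ be the class of $t\mapsto\operatorname{Det}(v|_{[0,t]})$. The standard properties of the determinant [HS] give
$$d(vw)=d(v)+d(w),\qquad d(e^{2\pi ix})=\hat x(\cdot)-\hat x(0),\qquad d(v\circ r)=d(v)\circ r.$$
Also, $d$ vanishes on constants. Since identity components of unitary groups are generated by exponentials, $d$ induces homomorphisms
$$\det:K_1(N)\to W,\qquad \delta:K_1(F)\to W/V.$$
The formula for $d(e^{2\pi ix})$ shows that
$$\det\circ(\partial_Nh)_1=h,\qquad \det\circ\partial'=-\rho\ \text{ on }K_0(D).\tag{6}$$
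For the first identity, use a lift in $L$, which vanishes at $0$. For the second, use a lift of compact support.

**Lemma 4.1.** For $h\in\operatorname{Hom}(K_1(A),V_b)$, we have $\partial h=0$ if and only if $h\in\rho\circ\operatorname{Hom}(K_1(A),K_0(D))$.

*Proof.* The kernel of $\partial$ is $q_*KK(A,SP)$. Traces are constant along continuous paths of projections, so $q_*=\rho\circ(\mathrm{ev}_0)_*$ on $K_0(P)$. This gives one inclusion. For the other, the UCT realizes every homomorphism $K_1(A)\to K_0(D)$ by an element of $KK(A,SD)$, to which we apply $\iota_*$. ∎

**Lemma 4.2.** Let $\varphi,\psi:A\to D$ have the same KK-class and agree on traces. Let $u\in P$ be any unitary with $q\circ\operatorname{Ad}u\circ\psi=q\circ\varphi$. Then
$$[\operatorname{Ad}u\circ\psi,\varphi]=\partial h\quad\text{in }KK(A,P_2)$$
for some $h$. Every such $h$ takes values in $V$ and satisfies $\tilde\eta(\psi,\varphi)=[h]$.

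*Proof.* The class maps to $\iota_*([\psi]-[\varphi])=0$ in $KK(A,P)$, so it equals $\partial h$ for some $h$. Multiplying $u$ by a unitary in $1+P_2$ does not change the class. By Lemma 3.3(a), we may thus assume that $u=1$ on $[0,1]$.

Let $\pi:M\to A$ be the quotient map of the mapping torus, which is separable and nuclear. Define $a,b:M\to P$ by
$$a(x,f)(t)=\begin{cases}f(t),&t\le1,\\ u(t)\psi(x)u(t)^*,&t\ge1,\end{cases}\qquad b(x,f)(t)=\varphi(x).$$
Their difference takes values in $N$. Put $\mu=[a,b]\in KK(M,N)$. A path of conjugates of a fixed unitary has determinant zero, so $\det\circ\mu_1=R$.

Modulo $P_0$, the pair $(a,b)$ equals $(\operatorname{Ad}u\circ\psi\pi,\varphi\pi)$. Hence $\mu-\pi^*\partial_Nh$ maps to zero in $KK(M,P_2)$. It therefore equals $\partial'\beta$ for some $\beta\in KK(M,SD)$. By (6),
$$R-h\circ\pi_1=-\rho\circ\beta_1,\qquad\text{where }\beta_1:K_1(M)\to K_0(D).$$
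Composing with a splitting $s$ of $\pi_1$ gives $h=Rs+\rho\beta_1s$. Both assertions follow. ∎

Call $\xi\in KK(A,F)$ *stationary* if its image in $KK(A,P)$ lies in $\iota_*KK(A,D)$ and $\delta\circ\xi_1=0$. We use the same symbol for an element of $KK(A,P_2)$ and its image in $KK(A,F)$. By (6), $\delta\circ(\partial h)_1$ is $h$ modulo $V$.

**Lemma 4.3.** If $\xi\in KK(A,F)$ maps to $\iota_*\kappa$ in $KK(A,P)$, then $\xi-\partial h$ is stationary for some $h\in\operatorname{Hom}(K_1(A),V_b)$.

*Proof.* Let $\xi_1(x)=[v]$. After stabilization, $v$ is a constant unitary times a product of exponentials over $P$. So $d(v)$ is bounded, and $\delta\xi_1$ takes values in $V_b/V$. Let $h$ be its composition with a linear section $V_b/V\to V_b$. ∎

**Proposition 4.4.** Let $\theta:A\to F/P_2$ have $\theta^\dagger$ full in $Q$. Let $\Psi:A\to F/P_0$ be a lift whose class in $KK(A,F)$ is stationary. Then $\Psi=\operatorname{Ad}u\circ\psi$ in $D_c$, for a unitary $u\in P$ and a \*-homomorphism $\psi:A\to D$.

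*Proof.* Let $r$ be a reparametrization. The map $r^*-\mathrm{id}$ sends $F$ into $N$ and $P$ into $L$. In particular, $r^*\Psi$ is another lift of $\theta$. Put
$$\mu=[r^*,\mathrm{id}]_*[\Psi]\in KK(A,N).$$
By naturality, the image of $\mu$ in $KK(A,J)$ is $[r^*\Psi,\Psi]$.

The image of $\mu$ in $KK(A,L)$ is $[r^*,\mathrm{id}]_*\iota_*\kappa$ for some $\kappa$. This vanishes because $r^*\iota=\iota$. So $\mu=\partial_Nh$ for some $h$.

Let $x\in K_1(A)$, and represent $[\Psi]_1(x)$ by a unitary $v$ over $F$. By (6),
$$h(x)=\det(\mu_1(x))=d(v)\circ r-d(v).$$
This is zero, since stationarity gives $d(v)\in V$. Hence $\mu=0$ and $[r^*\Psi,\Psi]=0$. Apply Lemmas 3.4(c) and 3.5. ∎

## 5. Asymptotic classification

Let $H(A,D)$ be the space of \*-homomorphisms $\varphi:A\to D$ for which $\varphi^\dagger:A^\dagger\to D$ is full. The trace map of such a $\varphi$ means $V(\varphi^\dagger)$.

**Theorem 5.1.**

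(a) Every $\kappa\in KK(A,D)$, together with a compatible faithful trace map $\gamma:V(A^\dagger)\to V$, is induced by an element of $H(A,D)$.

(b) Let $\varphi,\psi\in H(A,D)$ agree on K-theory and traces. They are asymptotically equivalent if and only if $\tilde\eta(\psi,\varphi)=0$. In that case they are strongly asymptotically equivalent.

(c) For each $\varphi\in H(A,D)$, every element of $\mathcal E(A,D)$ equals $\tilde\eta(\psi,\varphi)$ for some such $\psi$.

*Proof.* (a) Take $\theta$ from Lemma 3.3(c). By Lemma 3.2(a), $\theta^\dagger$ is full. Under (5),
$$[\theta]=\gamma\rho=\rho\kappa_0=q_*\iota_*\kappa .$$
So $\theta$ has a lift $\Phi$ by Lemma 3.4(a).

By exactness, there is $\lambda\in KK(A,P_2)$ such that $[\Phi]+\lambda\in KK(A,F)$ maps to $\iota_*\kappa$. By Lemma 4.3, we may choose $\lambda$ so that $[\Phi]+\lambda$ is also stationary. Lemma 3.4(b) gives a lift $\Psi$ with $[\Psi,\Phi]=\lambda$, so that $[\Psi]=[\Phi]+\lambda$. Proposition 4.4 gives $\Psi=\operatorname{Ad}u\circ\psi$. Then $\psi$ has trace map $\gamma$, and $\iota_*[\psi]=\iota_*\kappa$. Evaluating at $0$ gives $[\psi]=\kappa$.

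(b) Suppose that $u$ implements an asymptotic equivalence. Then $[\psi]=[\varphi]$, and $[\operatorname{Ad}u\circ\psi,\varphi]$ comes from $KK(A,P_0)=0$. Lemma 4.2 with $h=0$ gives $\tilde\eta(\psi,\varphi)=0$.

Conversely, suppose that $\tilde\eta(\psi,\varphi)=0$. Then $[\psi]=[\varphi]$. Take $u$ from Lemma 3.3(b). By Lemma 4.2, (1) and Lemma 4.1, we have $[\operatorname{Ad}u\circ\psi,\varphi]=0$. By Lemma 3.3(a) we may assume $u(0)=1$. Lemma 3.4(c), applied to $\theta=q\varphi$, now gives a strong asymptotic equivalence.

(c) Let $x\in\mathcal E(A,D)$. By (a) and the UCT, there is $\psi_1$ agreeing with $\varphi$ on K-theory and traces such that $\tilde\eta(\psi_1,\varphi)$ and $x$ have the same Ext components. By (1), $x-\tilde\eta(\psi_1,\varphi)=[h]$ for some $h:K_1(A)\to V$.

Choose a lift $\Psi$ of $q\psi_1$ with $[\Psi,\psi_1]=\partial h$. Since $h$ takes values in $V$, the class $[\Psi]=[\psi_1]+\partial h$ is stationary. So $\Psi=\operatorname{Ad}u\circ\psi$, where $\psi$ has the same KK-class and traces as $\psi_1$. Lemma 4.2 gives $\tilde\eta(\psi,\psi_1)=[h]$, and (3) gives $\tilde\eta(\psi,\varphi)=x$. ∎

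**Proof of Theorem C.** Let $e=1\oplus0\in M_2(D)$. A unital map $\varphi:A\to D$ is full exactly when $\varphi\oplus0\in H(A,M_2(D))$. The corner embedding identifies the KK-groups and the groups $\mathcal E$ for $D$ and $M_2(D)$, and it preserves $\tilde\eta$. A faithful trace map for $(A,D)$ extends to one for $(A^\dagger,M_2(D))$, by assigning to $1_{A^\dagger}-1_A$ the trace of $1-e$.

Suppose that $\psi'\in H(A,M_2(D))$ satisfies $[\psi'(1)]=[e]$. Both $\psi'(1)$ and its complement are full. By (Q2), $\psi'(1)$ is unitarily equivalent to $e$. So $\psi'$ is unitarily conjugate to $\psi\oplus0$ for a unital $\psi$. Theorem 5.1 therefore gives both existence assertions.

If $(w_t)$ implements an asymptotic equivalence between $\psi\oplus0$ and $\varphi\oplus0$, then $\|[w_t,e]\|\to0$. The unitary parts of $ew_te$, for large $t$, implement one between $\psi$ and $\varphi$. The rest follows from Theorem 5.1(b) and (3). ∎

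## 6. Homotopy of embeddings

Let $H_\gamma(A,D)\subset H(A,D)$ be the subspace with trace map $\gamma$. For compact metrizable $X$, continuous maps $X\to H(A,D)$ are the same as elements of $H(A,C(X,D))$. We regard $S^kD$ as the ideal of functions in $C(\mathbb S^k,D)$ vanishing at the base point.

**Proposition 6.1.** Let $A$ be separable, nuclear and satisfy the UCT. Let $\mathcal H$ be $H(A,D)$ or $H_\gamma(A,D)$.

(a) Two maps $X\to\mathcal H$ are homotopic if and only if they have the same class in $KK(A,C(X,D))$.

(b) For $k\ge1$, the map $\Psi\mapsto[\Psi,\varphi]$ is an isomorphism $\pi_k(\mathcal H,\varphi)\cong KK(A,S^kD)$.

*Proof.* (a) Replacing $D$ by $C(X,D)$, we may assume that $X$ is a point. Necessity is clear. Suppose that $\psi_0,\psi_1$ have the same class $\kappa$, and trace maps $\gamma_0,\gamma_1$.

Theorem 5.1(a), for the codomain $C([0,1],D)$, gives a path $(\Phi_s)$ with class $\kappa$ and trace maps $(1-s)\gamma_0+s\gamma_1$. Write $\tilde\eta(\psi_i,\Phi_i)=[h_i]$ for $i=0,1$. By Theorem 5.1(c), there is a path $(\Psi_s)$ with the same trace maps as $(\Phi_s)$ and
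$$\tilde\eta(\Psi,\Phi)=[\,s\mapsto(1-s)h_0+sh_1\,].$$
By (2) and (3), $\tilde\eta(\Psi_i,\psi_i)=0$. So $\Psi_i$ and $\psi_i$ are strongly asymptotically equivalent, hence homotopic through maps with trace map $\gamma_i$. Concatenate the three paths.

(b) The map is a homomorphism, because the pinch map of $\mathbb S^k$ induces addition in KK. If $[\Psi,\varphi]=0$, then $\Psi$ is freely null-homotopic by (a). It is therefore trivial in $\pi_k$.

Let $y\in KK(A,S^kD)$. Since $\mathbb S^k$ is connected, $\rho$ vanishes on the image of $K_0(S^kD)$ in $K_0(C(\mathbb S^k,D))$. So $[\varphi]+y$ is compatible with the constant trace map of $\varphi$. Realize this pair by Theorem 5.1(a). By (a), the value at the base point is homotopic to $\varphi$, so the family can be deformed to a based one. Its image is $y$. ∎

The next proof follows the outline of Dadarlat's argument for Kirchberg algebras [D], and the map $\chi$ below is his.

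**Proof of Theorem D.** Let $\mathcal P$ be the path component of $e$ among the projections of $M_2(D)$. Let $\mathcal H$ consist of those $\psi'\in H(A,M_2(D))$ with $\psi'(1)\in\mathcal P$. If $\mathcal X=\operatorname{Emb}_\gamma(A,D)$, require also that $\psi'$ have the trace map of $\varphi\oplus0$.

Nearby projections are conjugate by a unitary depending continuously on them. Hence evaluation at $1$ is a locally trivial bundle $\mathcal H\to\mathcal P$ with fibre $\mathcal X$. Proposition 6.1 computes the homotopy groups of $\mathcal H$. With $\mathbb C$ in place of $A$, it also computes those of $\mathcal P$.

(1) Necessity is clear. If $[\varphi]=[\psi]$, Proposition 6.1(a) gives a path $\Psi_s$ from $\varphi\oplus0$ to $\psi\oplus0$. Write $\Psi_s(1)=w_sew_s^*$ for a unitary path with $w_0=1$. Then $\operatorname{Ad}w_s^*\circ\Psi_s$ is the required path in $\mathcal X$.

(2) Choose a unitary path from $w_0=u\oplus u^*$ to $w_1=1$. The loop $w_tew_t^*$ represents $\pm[u]$ in $\pi_1(\mathcal P)=K_0(SD)=K_1(D)$. It lifts to the path $\operatorname{Ad}w_t\circ(\varphi\oplus0)$ from $\operatorname{Ad}u\circ\varphi$ to $\varphi$. These endpoints lie in one component of the fibre exactly when $[u]$ comes from $\pi_1(\mathcal H)=KK(A,SD)$. By the UCT, this is the stated condition.

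(3) Put $I=S^kD$. A based map $\Psi:\mathbb S^k\to\mathcal X$ is a unital homomorphism $A\to C(\mathbb S^k,D)$. For $f\in C_A$, the function $\Psi\circ f-\varphi\circ f$ lies in $SI$. The resulting Cuntz pair defines a map
$$\chi:\pi_k(\mathcal X,\varphi)\to KK(C_A,SI),$$
which is a homomorphism by the pinch map argument. Compare the homotopy sequence of the bundle with the KK-sequence of $0\to SA\to C_A\xrightarrow{\mathrm{ev}_0}\mathbb C\to0$:
$$\begin{array}{ccccccccc}
\pi_{k+1}(\mathcal H)&\to&\pi_{k+1}(\mathcal P)&\to&\pi_k(\mathcal X)&\to&\pi_k(\mathcal H)&\to&\pi_k(\mathcal P)\\
\downarrow\cong&&\downarrow\cong&&\downarrow\chi&&\downarrow\cong&&\downarrow\cong\\
KK(A,SI)&\to&K_0(SI)&\xrightarrow{\mathrm{ev}_0^*}&KK(C_A,SI)&\to&KK(A,I)&\to&K_0(I).
\end{array}$$
The first and last lower arrows are restriction to $\mathbb C1$. The third is restriction to $SA$ followed by desuspension. So the first, third and fourth squares commute. By the five lemma, it suffices to show that the second commutes up to sign.

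Represent an element of $\pi_{k+1}(\mathcal P)$ by a loop of projections $p_t\in e+M_2(I)$ based at $e$. Write $p_t=w_tew_t^*$ for a unitary path $w_t\in1+M_2(I)$ with $w_1=1$. Then $w_0=u\oplus u'$ is diagonal. Up to orientation, the boundary of the loop is represented by $\operatorname{Ad}u\circ\varphi$.

Let $g,l:[0,1]\to[0,1]$ be continuous, with $g(0)=l(0)=0$ and $g(1)=1$. Consider the two homomorphisms sending $f\in C_A$ to
$$t\mapsto\operatorname{Ad}w_{l(t)}\big(\varphi(f(g(t)))\oplus0\big)\qquad\text{and}\qquad t\mapsto\varphi(f(g(t)))\oplus0.$$
Their difference lies in $M_2(SI)$, because $f(0)$ is scalar, $w_0$ commutes with $e$, and $f(1)=0$. The pairs $(g,l)$ form a convex set, so all these Cuntz pairs have the same class.

For $g(t)=t$ and $l=0$, the class is $\chi(\operatorname{Ad}u\circ\varphi)$. For $g(t)=\max(0,2t-1)$ and $l(t)=\min(2t,1)$, the two maps agree on $[\frac12,1]$. On $[0,\frac12]$ they are $f(0)p_{2t}$ and $f(0)e$. So the class is also $\mathrm{ev}_0^*([p]-[e])$, as required. ∎

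## 7. Automorphisms

We first pass from endomorphisms to automorphisms. The following asymptotic version of Elliott intertwining is of a kind familiar from work of Kirchberg and of Gabe–Szabó. We include a proof, whose last step follows [R2, Proposition 2.3.5].

**Lemma 7.1.** Let $\alpha,\beta$ be unital endomorphisms of a separable unital C\*-algebra $D$, with $\alpha\beta$ and $\beta\alpha$ asymptotically inner. Then $\alpha$ is strongly asymptotically equivalent to an automorphism.

*Proof.* Write $\beta\alpha=\lim\operatorname{Ad}u_t$ and $\alpha\beta=\lim\operatorname{Ad}v_t$. In particular, $\alpha$ is injective. Put $w_t=v_t^*\alpha(u_t)$. For $a,b\in D$,
$$\|[w_t,\alpha(a)]\|\to0,\qquad \|w_t^*bw_t-\alpha(u_t^*\beta(b)u_t)\|\to0.$$

Fix finite sets $\mathcal F,\mathcal F'\subset D$ and $\varepsilon>0$. Choose $t$ so that $\|[w_s,\alpha(a)]\|<\varepsilon/4$ for all $s\ge t$ and $a\in\mathcal F$, and so that $\operatorname{dist}(w_t^*bw_t,\alpha(D))<\varepsilon$ for $b\in\mathcal F'$. For $s\ge t$ put
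$$y_s=w_s^*w_tw_s,\qquad z_s=w_ty_s^*.$$
Then $z_t=1$, and every $z_s$ commutes with $\alpha(\mathcal F)$ to within $\varepsilon$. Moreover, $z_s^*bz_s=y_s(w_t^*bw_t)y_s^*$ and $\operatorname{dist}(y_s,\alpha(D))\to0$. So $\operatorname{dist}(z_s^*bz_s,\alpha(D))<\varepsilon$ for large $s$ and $b\in\mathcal F'$.

Let $(a_i)$ be dense in $D$. By the preceding paragraph, we can recursively choose unitary paths from $1$ to unitaries $z^{(n)}$, and elements $c_{n,i}\in D$ for $i\le n$, with the following properties:

- The $n$th path commutes to within $2^{-n}$ with $\alpha(a_i)$ for $i\le n$, and with $\alpha(c_{m,i})$ for $i\le m<n$.
- With $Z_n=z^{(1)}\cdots z^{(n)}$, we have $\|Z_n^*a_iZ_n-\alpha(c_{n,i})\|<1/n$ for $i\le n$.

Multiply the $n$th path on the left by $Z_{n-1}$, where $Z_0=1$, and concatenate. This gives a path $U_t$ with $U_0=1$ such that $\operatorname{Ad}U_t\circ\alpha$ converges to an injective homomorphism $\theta$. Since $\|\theta(c_{n,i})-a_i\|\le1/n+2^{-n}$, the map $\theta$ is onto. ∎

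From now on $A$ is as in Theorems A and B. It is admissible, and by simplicity every trace map on $V(A)$ is faithful.

**Lemma 7.2.** Let $X$ be a finite CW complex. Let $(\Psi_x)_{x\in X}$ be a continuous family of unital endomorphisms of $A$, each inducing isomorphisms of $K_*(A)$ and an order isomorphism of $V(A)$. Then $\Psi:A\to C(X,A)$ is strongly asymptotically equivalent to a continuous family of automorphisms.

*Proof.* Put $D=C(X,A)$, and let $j:A\to D$ be the inclusion of constants. Let $\tilde\Psi:D\to D$ be the $C(X)$-linear extension of $\Psi$.

On the subquotient belonging to an open $n$-cell, $\tilde\Psi$ is homotopic to $S^n\Psi_x$ for a point $x$ of that cell. By induction and the five lemma, $\tilde\Psi$ is an isomorphism on K-theory. By the UCT, it is an isomorphism on $KK(A,D)$. The maps $V(\Psi_x)$ are surjective isometries, so their inverses also depend continuously on $x$. Thus $V(\tilde\Psi)$ is an order automorphism of $C(X,V(A))$.

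Theorem C(1) gives a unital $\Phi:A\to D$ such that $\tilde\Psi\Phi$ and $j$ have the same KK-class and traces. Write $\tilde\eta(j,\tilde\Psi\Phi)=[h]$. By Theorem C(2), choose $\Phi'$ with
$$\tilde\eta(\Phi',\Phi)=[V(\tilde\Psi)^{-1}h].$$
By (2) and (3), $\tilde\eta(\tilde\Psi\Phi',j)=0$. Hence $\tilde\Psi\tilde\Phi'$ is asymptotically inner. In particular, the family $\Phi'$ also satisfies the hypotheses of the lemma.

So, in the monoid of such families modulo asymptotic equivalence, every element has a right inverse. The monoid is therefore a group, and $\tilde\Phi'\tilde\Psi$ is asymptotically inner too. Apply Lemma 7.1. The resulting automorphism of $D$ is $C(X)$-linear, so it is a family of automorphisms of $A$. ∎

**Proof of Theorem A.** (1) Let $\alpha,\beta\in\operatorname{Aut}_{\rm Ell}(A)$. The map $(a,f)\mapsto(a,\alpha\circ f)$ of mapping tori shows that $\tilde\eta(\alpha\beta,\alpha)=\tilde\eta(\beta)$. By (3), $\tilde\eta$ is a homomorphism. By Theorem C(2), its kernel is $\operatorname{AInn}(A)$, and every class is realized by an endomorphism. Lemma 7.2, with $X$ a point, replaces that endomorphism by an automorphism.

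(2) By [CGSTW, Theorem B], an automorphism is approximately inner exactly when it acts trivially on traces, on total K-theory, and on the Hausdorffized unitary algebraic $K_1$-group $\overline K_1^{\rm alg}(A)$. Let $\alpha\in\operatorname{Aut}_{\rm Ell}(A)$.

By the universal multicoefficient theorem [DL], the kernel of the action of $KK(A,A)$ on total K-theory is $\operatorname{PExt}(K_*(A),K_{*+1}(A))$. So $\alpha$ acts trivially on total K-theory exactly when both of its extensions are pure.

By [T2], the determinant identifies the kernel of $\overline K_1^{\rm alg}(A)\to K_1(A)$ with $V(A)/\Lambda$. For a unitary matrix $v$ over $A$, choose, after stabilization, a path $f$ from $v$ to $\alpha(v)$. The class of $\alpha(v)v^*$ is then $R[(v,f)]+\Lambda$. Every element of $K_1(M)$ has the form $[(v,f)]$. So $\alpha$ acts trivially on $\overline K_1^{\rm alg}(A)$ exactly when $R(K_1(M))\subset\Lambda$.

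(3) Let $(\alpha_s)$ be a path in $\overline{\operatorname{Inn}}(A)$ from an inner automorphism to $\alpha$. As a map into $C([0,1],A)$, it has the same KK-class and traces as the inclusion $j$. Its invariant relative to $j$ is therefore $[s\mapsto h_s]$ for a continuous path $h_s\in\operatorname{Hom}(K_1(A),V(A))$, and $\tilde\eta(\alpha_s)=[h_s]$. By part (2), each $h_s$ takes values in $\Lambda$. Since $[h_0]=0$, the homomorphism $h=h_1-h_0$ has the required properties.

Conversely, let $h_s\in\operatorname{Hom}(K_1(A),\Lambda)$ be a path from $0$ to $h$, where $\tilde\eta(\alpha)=[h]$. Theorem C(2) and Lemma 7.2 give a path of automorphisms $\beta_s\in\operatorname{Aut}_{\rm Ell}(A)$ with $\tilde\eta(\beta_s)=[h_s]$. By part (2), this path lies in $\overline{\operatorname{Inn}}(A)$. By part (1), $\beta_0$ and $\alpha\beta_1^{-1}$ lie in $\operatorname{AInn}(A)\subset\operatorname{HInn}(A)$. Hence $\alpha\in\operatorname{HInn}(A)$.

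If $\Lambda=V(A)$, then $\operatorname{Hom}(K_1(A),\Lambda)$ is path connected. The last assertion then follows from part (2) and the exact sequence (1). ∎

**Proof of Theorem B.** Let $G$ be the group of automorphisms fixing all traces, and put $\mathcal X=\operatorname{Emb}_{\rm id}(A,A)\supset G$.

*Step 1: $G$ and $\mathcal X$ have the same homotopy groups.* Consider a family $\Psi:X\to\mathcal X$ inducing isomorphisms on K-theory. Lemma 7.2 gives a homotopy $(\Psi^t)_{t\in[0,\infty]}$ in $\mathcal X$ from $\Psi$ to a family in $G$. For finite $t$ we have $\Psi_x^t=\operatorname{Ad}u_t(x)\circ\Psi_x$. So if $\Psi_x\in G$, then $\Psi_x^t\in G$ for all $t$.

Taking $X=[0,1]$ shows that elements of $G$ that are homotopic in $\mathcal X$ are homotopic in $G$. Taking $X$ to be a disc shows that $\pi_k(G)\to\pi_k(\mathcal X,\mathrm{id})$ is injective. For a based family on $\mathbb S^k$ with base point $x_0$, the based homotopy $(\Psi_{x_0}^t)^{-1}\Psi_x^t$ proves surjectivity. By Theorem D,
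$$\chi:\pi_k(G)\xrightarrow{\ \cong\ }KK(C_A,S^{k+1}A).\tag{7}$$

*Step 2: lifting the action on traces.* Let $X$ be a finite CW complex and $g:X\to\Gamma(A)$ a continuous map. It defines a trace map $V(A)\to C(X,V(A))$ compatible with $[j]$. By Theorem C(1) and Lemma 7.2, $g$ lifts to a continuous map $\beta:X\to\operatorname{Aut}(A)$ with $[\beta_x]=1$ for all $x$. If $g(x_0)=1$, we can arrange $\beta_{x_0}=\mathrm{id}$ by replacing $\beta_x$ with $\beta_x\beta_{x_0}^{-1}$.

*Step 3: the groups $\pi_k$.* The identity path component of $\operatorname{Aut}(A)$ acts trivially on K-theory, so there is a homomorphism
$$(\chi,V_*):\pi_k(\operatorname{Aut}(A))\to KK(C_A,S^{k+1}A)\oplus\pi_k(\Gamma(A)).$$
It is surjective: Step 2 realizes any second coordinate, and (7) lets us correct the first.

Suppose that $\alpha:\mathbb S^k\to\operatorname{Aut}(A)$ represents an element of the kernel. Extend $V(\alpha)$ over the disc, and lift the extension to a based map $\beta$ by Step 2. Then $(\beta|_{\mathbb S^k})^{-1}\alpha$ takes values in $G$ and is based homotopic to $\alpha$. Its $\chi$-class vanishes, so it is null-homotopic by (7). Hence $(\chi,V_*)$ is an isomorphism.

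*Step 4: path components.* The conditions for $\alpha$ to be homotopic to an inner automorphism are necessary by homotopy invariance of KK. If they hold, lift a path from $1$ to $V(\alpha)$ by Step 2. This reduces us to the case $\alpha\in G$ and $[\alpha]=1$, where Theorem D(1) and Step 1 apply. The criterion for $\operatorname{Ad}u$ follows from Theorem D(2) and Step 1. ∎
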